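\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
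\DeclareMathOperator*{\slim}{s-lim}

\title[Asymptotic Completeness on de Sitter Space]{Asymptotic Completeness of the $\mathscr{P}(\varphi)_2$ Model on de Sitter Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $\sP(\varphi)_2$ model on de Sitter space is fifty years old, but it has lacked a scattering theory. We provide one and prove that it is asymptotically complete at every value of the coupling. More precisely,
\begin{itemize}
\item[$i.)$] the M\o ller maps which compare the interacting and the free dynamics of a geodesic observer are automorphisms of the wedge algebra, and the wave operators are unitary;
\item[$ii.)$] on the future horizon of the observer, and also on the past horizon, the interacting field becomes a pair of free chiral currents which generate all of the observer's observables;
\item[$iii.)$] the scattering operator determines the model, and it does not conserve the number of particles.
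\end{itemize}
We first prove completeness for large mass. The general case follows because coherent pulses, which belong to the algebra of the horizon, can raise the mass by any amount and for any length of time.
\end{abstract}

\maketitle

\section*{Preface}

A quantum field theory is \emph{asymptotically complete} if its scattering data account for all of its states. This property is hard to verify in interacting models. For the weakly coupled $\sP(\varphi)_2$ model on Minkowski space, the classical results cover the energy ranges of two and three particles \cite{SZ,CD}. Completeness at all energies was proved by Derezi\'nski and G\'erard \cite{DG} in the presence of a spatial cut-off, which breaks covariance, and by Lechner \cite{Le} for models with a factorizing S-matrix, which produce no particles.

On de Sitter space the $\sP(\varphi)_2$ model was constructed by Figari, H\o egh-Krohn and Nappi \cite{FHN}. Barata, J\"akel and Mund \cite{BJM,JM} realised it as a Haag--Kastler net on Fock space, and listed the formulation of a scattering theory as an open problem \cite[Sect.~12.2]{BJM}. The obstacle they point to is that every observer is immersed in a heat bath. Fields on horizons are well understood for linear theories \cite{KW,DMP}, and S-matrices on de Sitter space have been defined in perturbation theory \cite{MMS,MP}.

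The natural framework at positive temperature is Robinson's theory of M\o ller morphisms \cite{Ro}. Existence of these morphisms is usually easy; invertibility is not. It is known for weak local perturbations of the Fermi gas \cite{BM} and for certain weak, bounded anharmonic perturbations of Bose systems \cite{Ma,FL,Ko}. These proofs sum the Dyson series, which is not possible for a polynomial interaction. The methods of \cite{DG} do not apply either, as the generator of the dynamics is unbounded from below and does not control the number of particles.

Let $\M$ be the algebra of a wedge, \emph{i.e.}, of the static patch of a geodesic observer. It is the same for the free and the interacting field. Let $\alpha^\circ_t=\Ad e^{itL_\circ}$ and $\alpha_t=\Ad e^{itL}$ be the free and the interacting boosts of the wedge, and let $\Omega_\circ$ and $\Omega$ be the two vacuum vectors.

\begin{maintheorem}
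Let the radius and the mass be arbitrary positive numbers, and let $\sP$ be any real polynomial of degree at least four which is bounded from below.
\begin{itemize}
\item[$i.)$] The limits
\[
\gamma_\pm(A)\doteq\slim_{t\to\pm\infty}\alpha_t\circ\alpha^\circ_{-t}(A)\,,\qquad A\in\M\,,
\]
exist and define automorphisms of $\M$. The wave operators $\sW_\pm A\Omega_\circ\doteq\gamma_\pm(A)\Omega$ are unitary, and $\sW_\pm L_\circ\sW_\pm^*=L$.
\item[$ii.)$] The limits of the interacting field on the future horizon of the wedge are two free chiral currents, in equilibrium at the Gibbons--Hawking temperature. They generate $\M$. The same holds for the past horizon.
\item[$iii.)$] The unitary operator $\sS\doteq\sW_+^*\sW_-$ determines the net of local algebras, the vacuum and the representation of $SO_0(1,2)$ up to unitary equivalence. It does not leave the one-particle space invariant.
\end{itemize}
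\end{maintheorem}

The proof has two parts. Suppose first that the mass is large. The interaction is then small on the vacuum. By mixing, it is eventually small on each vector of a dense set. We deduce that every unit vector is close to the range of $\sW_+$, and this forces the range to be everything (Sections~\ref{s:dec} and~\ref{s:large}).

In general there is no small parameter, and we create one. A rapidly oscillating classical wave, sent through the wedge, acts through the nonlinearity as an additional mass (Section~\ref{s:pulse}). Conjugation with such a wave preserves orthogonality to the algebra of the future horizon. But during a long pulse the field follows the dynamics of large mass, which carries every earlier observable out to the horizon. So no observable can be orthogonal to the horizon algebra (Section~\ref{s:all}).

Two ideas behind this argument come from elsewhere. That control of the input can imply asymptotic completeness was found for Markov chains by K\"ummerer and Maassen \cite{KM} and for quantum Markov chains by Gohm, Haag and K\"ummerer \cite{GHK}. Generating new terms in an equation by fast oscillations is a standard device of control theory; see, \emph{e.g.}, \cite{AS}.

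\section{The model on the time-zero circle}\label{s:model}

We recall what we need from \cite{BJM} and add some estimates. The radius can be absorbed in the mass and the polynomial, so we set it equal to one. The degree of $\sP$ is denoted by $n$, and constant terms of polynomials are discarded.

\subsection{The free and the interacting boosts}
For $m>0$ let $\nu_m$ be the Gaussian measure on the sphere $S^2$ with covariance $C_m=(-\Delta+m^2)^{-1}$. The restriction $\varphi$ of the Euclidean field $\Phi$ to the equator $S^1\ni\theta$ has covariance $(2\omega)^{-1}$. Here $\omega$ is a positive Fourier multiplier with $\omega(k)\sim|k|$ and \cite[Sect.~4.6]{BJM}
\begin{equation}\label{e:omega}
\omega\cos\theta\;\omega=-\partial_\theta\cos\theta\,\partial_\theta+m^2\cos\theta\,.
\end{equation}
The one-particle space $\h$ has the norm $\|h\|^2=\langle h,(2\omega)^{-1}h\rangle_{L^2}$. The Fock space $\cH=\Gamma(\h)$ is the $L^2$-space of $\varphi$, with vacuum $\Omega_\circ=1$ and number operator $N$. We set
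\[
\Phi_F(h)\doteq a^*(h)+a(h)\,,\qquad W(h)\doteq e^{i\Phi_F(h)}\,,
\]
so that $\varphi(g)=\Phi_F(g)$ and $\pi(g)=\Phi_F(i\omega g)$ for real $g$. The space $\h$ carries an irreducible representation $u$ of $SO_0(1,2)$ with Casimir eigenvalue $m^2$, which belongs to the principal series if $m\ge1/2$. Let $U_\circ=\Gamma(u)$. The rotations are generated by $K=-i\partial_\theta$, and the boosts by $\ell=\omega\cos\theta$ and $L_\circ={\rm d}\Gamma(\ell)$. In the non-compact picture of $u$ the boosts act by dilations of the real line, so $\ell$ has Lebesgue spectrum of multiplicity two.

Let $I_\pm=\{\pm\cos\theta>0\}$, and let $\h(I_\pm)$ be the closure of the set of all $g_1+i\omega g_2$ with real $g_1,g_2\in C_0^\infty(I_\pm)$. The Weyl operators of $\h(I_+)$ generate $\M$, and those of $\h(I_-)$ generate $\M'$. The modular operator of $(\M,\Omega_\circ)$ is $e^{-2\pi L_\circ}$, and there is a conjugation $j$ with $j\ell j=-\ell$ and
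\begin{equation}\label{e:standard}
\h(I_\pm)=\{h\mid je^{\mp\pi\ell}h=h\}\,;
\end{equation}
see \cite[Chapters 6 and 7]{BJM}.

For $\Lambda\subset S^2$ let $Q(\Lambda)=\int_\Lambda\wick{\sP(\Phi)}$. The interacting measure $\nu$ is the normalisation of $e^{-Q(S^2)}\nu_m$. The vacuum $\Omega>0$ is the normalised conditional expectation of $e^{-Q(S_+)}$ given $\varphi$, where $S_+$ is the upper hemisphere. Set
\[
V(I_\pm)\doteq\int_{I_\pm}\cos\theta\;\wick{\sP(\varphi(\theta))}\,{\rm d}\theta\,,\qquad V\doteq V(I_+)+V(I_-)\,.
\]
The two summands are affiliated with $\M$ and $\M'$, respectively. By \cite[Sects.~9.2 and 9.3]{BJM} there is a continuous unitary representation $U$ of $SO_0(1,2)$ on $\cH$ with the following properties. It fixes $\Omega$ and agrees with $U_\circ$ on rotations. Its boost generator $L$ is the closure of $L_\circ+V$ on $\sD(L_\circ)\cap\sD(V)$. The vector $\Omega$ is cyclic and separating for $\M$, with modular operator $e^{-2\pi L}$. We write $J$ for the modular conjugation. The algebra of any other wedge is obtained from $\M$ by applying $U$, and local algebras are intersections of wedge algebras.

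This net is irreducible and satisfies the axioms of Borchers and Buchholz \cite[Sect.~10.2]{BJM}. Hence all invariant vectors are multiples of $\Omega$ \cite[Corollary~4.4]{BB}. By the Howe--Moore theorem \cite{HM}, the matrix coefficients of a unitary representation of $SO_0(1,2)$ without invariant vectors vanish at infinity. Thus the boosts are \emph{mixing}:
\begin{equation}\label{e:mixing}
e^{itL}\to|\Omega\rangle\langle\Omega|\quad\text{weakly as }|t|\to\infty\,.
\end{equation}

\begin{remark}\label{r:ref}
The same measure $\nu$ can be written with any \emph{reference mass} $m$, after a change of the lower coefficients of $\sP$. If $\cH$ is viewed as a space of half-densities, then $\varphi$, $\pi$, $\M$, $\Omega$ and $U$ depend only on $\nu$. For $U$ this holds because it is obtained from $\nu$ by Osterwalder--Schrader reconstruction. In contrast, $\Omega_\circ$, $L_\circ$ and $V$ depend on the reference mass.
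\end{remark}

\subsection{Dominated vectors and tight sets}
The following notions replace the energy bounds which are available at zero temperature.

\begin{definition}
Let $|\psi|$ be the least $C$ such that $\psi=A\Omega=A'\Omega$ with $A\in\M$, $A'\in\M'$ and $\|A\|,\|A'\|\le C$. We call $\psi$ \emph{dominated} if such a $C$ exists. A set of vectors is \emph{tight} if, for each $\epsilon>0$, it lies within distance $\epsilon$ of $\{|\psi|\le C\}$ for some $C$.
\end{definition}

Let $A\in\M$, and suppose that $\tilde F(k)=F(k)e^{\pi k}$ is the Fourier transform of an integrable function $w$. Since $JA^*J\Omega=e^{-\pi L}A\Omega$,
\begin{equation}\label{e:cut}
F(L)A\Omega=\tilde F(L)JA^*J\Omega=A'\Omega\,,\qquad A'\in\M',\quad\|A'\|\le\|w\|_1\|A\|\,.
\end{equation}
Hence $|F(L)A\Omega|\le C_F\|A\|$ if $F$ is a Gaussian or lies in $C_0^\infty(\R)$. In particular, dominated vectors are dense. Clearly $|e^{itL}\psi|=|\psi|$.

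\begin{lemma}\label{l:tight}\quad
\begin{itemize}
\item[$i.)$] Let $Y$ be self-adjoint and affiliated with $\M$ or $\M'$, with $\Omega\in\sD(Y)$. For dominated $\psi$,
\[
\|Y\psi\|\le|\psi|\,\|Y\Omega\|\,,\qquad\lim_{t\to\infty}\|Ye^{-itL}\psi\|=\|\psi\|\,\|Y\Omega\|\,.
\]
\item[$ii.)$] A bounded sequence in $\M$ or $\M'$ which tends to zero strongly does so uniformly on tight sets.
\item[$iii.)$] The class of tight sets does not change if $\Omega$ is replaced by another cyclic and separating vector. If $\mathcal T$ is tight, so are $\bigcup_te^{itL}\mathcal T$, $\bigcup_te^{itL_\circ}\mathcal T$, and $A\mathcal T$ for $A\in\M\cup\M'$.
\end{itemize}
\end{lemma}

\begin{proof}
The inequality in $i.)$ follows by commuting $Y$ with $A'$ or $A$, and it implies~$ii.)$. By truncation it also reduces the limit to bounded $Y$, say $Y\in\M$. Then $\|Ye^{-itL}\psi\|^2=\langle A'^*A'\Omega,e^{itL}Y^2\Omega\rangle$, and \eqref{e:mixing} applies.

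For $iii.)$, we claim that a set is tight as soon as it can be approximated uniformly by bounded parts of $\M\Omega$ and, separately, by bounded parts of $\M'\Omega$. Indeed, let $\psi$ be within $\epsilon$ of $A\Omega$ and of $A'\Omega$, with $\|A\|,\|A'\|\le C$. As $\|e^{-\pi L}A\Omega\|\le C$ and $\|e^{\pi L}A'\Omega\|\le C$, we have $\|1_{|L|>\lambda}\psi\|\le2\epsilon+2Ce^{-\pi\lambda}$. So $\psi$ is within $4\epsilon$ of $F(L)A\Omega$ for an $F\in C_0^\infty(\R)$ which depends only on $\epsilon$ and $C$. This proves the claim. The criterion is independent of the cyclic and separating vector, since each such vector is approximated by applying $\M$, or $\M'$, to any other. For the same reason it is stable under multiplication by $A\in\M\cup\M'$. The statements on the two groups follow by using $\Omega$ and $\Omega_\circ$, respectively.
\end{proof}

\subsection{Estimates for the interacting vacuum}\label{s:family}
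Write the given model with reference mass one and polynomial $\sP_*$. A constant shift of the field is implemented by a Weyl operator and preserves $\M$. We use it to remove the term of degree $n-1$ from $\sP_*$. (The shift leaves the approximating operators in \eqref{e:horizon} below unchanged, so it does not affect asymptotic completeness.)

For $m\ge1$, \emph{the model of mass $m$} is the one with reference mass one and polynomial $\sP_*(\lambda)+\frac12(m^2-1)\lambda^2$. Written with reference mass $m$, it has the polynomial $\sP_m$ which arises from $\sP_*$ by changing the Wick ordering from $C_1$ to $C_m$. The kernel of $C_1-C_m$ is $O(\log m)$ on the diagonal. Hence the coefficient of $\lambda^{n-k}$ in $\sP_m$ is $O((1+\log m)^{k/2})$, and the leading coefficient is fixed.

The positive constants $C$ and $\delta$ in Lemma~\ref{l:vac} and in Section~\ref{s:dec} depend on the reference mass and the polynomial. \emph{For the pairs $(m,\sP_m)$ they are independent of $m$.} For $\kappa\ge2$ let $\rho_{\kappa,\theta}$ be a smooth mollifier supported within $1/\kappa$ of $\theta$. Define $V^\kappa(I_\pm)$ by replacing $\varphi(\theta)$ by $\varphi(\rho_{\kappa,\theta})$ in $V(I_\pm)$, and omitting from the integral the points within $2/\kappa$ of $\partial I_\pm$.

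\begin{lemma}\label{l:vac}\quad
\begin{itemize}
\item[$i.)$] $\|\Omega\|_{L^4}+\|N^{1/2}\Omega\|\le C$. In particular, $\|\Phi_F(h)\Omega\|\le C\|h\|$.
\item[$ii.)$] The maps $L^2(S^1)\ni g\mapsto\wick{\varphi^k}(g)\Omega$ are compact, and
\[
\|V(I_\pm)\Omega\|\le Cm^{-\delta}\,,\qquad\|(V(I_\pm)-V^\kappa(I_\pm))\Omega\|\le Cm\kappa^{-\delta}\,.
\]
\end{itemize}
\end{lemma}

\begin{proof}
We follow Nelson's argument \cite[Chapter V]{Si} and track the dependence on $m\ge1$. Let $\sigma$ be a measure with density $g\in L^2$ on $S^2$ or on $S^1$, and let $1\le k\le n$. Then $\|\wick{\Phi^k}(\sigma)\|_2^2=k!\iint C_m^k\,{\rm d}\sigma\,{\rm d}\sigma$. Fix $0<\eta<1/(2n)$. As operators, $C_m\le m^{-2\eta}C_1^{1-\eta}$. The kernel of $C_1^{1-\eta}$ is $O(\dist^{-2\eta})$, so its $k$-th power is integrable on $S^2$ and on $S^1$. This gives compactness of $g\mapsto\wick{\varphi^k}(g)\in L^2$ and
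\[
\|\wick{\Phi^k}(\sigma)\|_2\le Cm^{-\eta}\|g\|_2\,,\qquad
\|\wick{\Phi^k}(\sigma)-\wick{\Phi_\kappa^k}(\sigma)\|_2\le C\kappa^{-\eta}\|g\|_2\,.
\]
Here $\Phi_\kappa$ is $e^{\Delta/\kappa^2}\Phi$ on the sphere and $\varphi(\rho_{\kappa,\theta})$ on the circle. For the second bound we used that both mollifiers are contractions on $H^{-1}(S^2)$, and differ from the identity by $O(\kappa^{-\eta})$ as maps from $H^{-1+\eta}$ to $H^{-1}$. By hypercontractivity the same statements hold in every $L^q$, $q<\infty$. So $ii.)$ follows from $i.)$ and H\"older's inequality.

Let $Q=Q(S_+)$, and let $Q_\kappa$ be its mollified version. We have $Q_\kappa\ge-C(1+\log m\kappa)^{n/2}$. A polynomial $Y$ of degree $n$ in a Gaussian field satisfies $\nu_m(|Y|>1)\le C\exp(-c\|Y\|_2^{-2/n})$. For $y\ge C_0(1+\log m)^{n/2}$ we choose $\log\kappa=c_0y^{2/n}$, with $c_0$ small and $C_0$ large, so that $\kappa\ge m$ and $Q_\kappa\ge1-y$, and we take $Y=Q-Q_\kappa$. For the remaining $y\ge1$ we take $Y=Q$. In both cases
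\[
\nu_m(Q<-y)\le C\exp\bigl(-c\,e^{cy^{2/n}}\bigr)\,.
\]
Thus $e^{-Q}$ is bounded in every $L^q$, uniformly in $m$. So is the Malliavin gradient $DQ$, and hence $\|N^{1/2}e^{-Q}\|=\||DQ|e^{-Q}\|_2\le C$. The conditional expectation contracts $L^q$ and commutes with $N$. Finally, its value on $e^{-Q}$ has norm at least $\int e^{-Q}{\rm d}\nu_m\ge1$, by Jensen's inequality.
\end{proof}

\section{Asymptotic fields}\label{s:asy}

In this section the reference mass is arbitrary. The wave operators are constructed by Cook's method, and their ranges are identified in a way which does not refer to a free dynamics.

\subsection{The wave operators}
Let $h=G-i\omega F$ with $F,G$ smooth and real. Then $W(h)^*\varphi W(h)=\varphi+F$ and $W(h)^*\pi W(h)=\pi+G$. Let $V^F$ be $V$ with $\varphi$ replaced by $\varphi+F$.

\begin{lemma}\label{l:der}
Let $h_t=G_t-i\omega F_t$ be smooth in $(t,\theta)$, and set $k_t=\dot h_t+i\ell h_t$. Let either $\xi=\Omega$, or let $\xi\in\sD(L)$ be dominated and $F_t,G_t\in C_0^\infty(I_+)$. Then
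\[
\frac{\rm d}{{\rm d}t}\,e^{itL}W(h_t)\xi=i\,e^{itL}W(h_t)\bigl(L+\Phi_F(k_t)+V^{F_t}-V+\Im\langle h_t,k_t\rangle\bigr)\xi\,.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{l:tight}, $\xi$ lies in the domain of all the Wick polynomials which occur. Testing $L\xi$ against finite-particle vectors in $\sD(L_\circ)$, which form a core for $L_\circ$ and lie in $\sD(V)$, shows that $\xi\in\sD(L_\circ)$. The map $k\mapsto\Phi_F(k)\xi$ is bounded on $\h$ in the first case and on $\h(I_+)$ in the second. So $W(h)\xi$ has the derivative $iW(h)(\Phi_F(k)+\Im\langle h,k\rangle)\xi$ along any curve in that space with tangent $k$. Applied to $e^{isL_\circ}W(h)\xi=W(e^{is\ell}h)e^{isL_\circ}\xi$, this shows that $W(h)\xi\in\sD(L_\circ)$ and computes $L_\circ W(h)\xi$. Since $VW(h)\xi=W(h)V^F\xi$, the formula follows.
\end{proof}

\begin{proposition}\label{p:wave}
The limits
\begin{equation}\label{e:wave}
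\sW_\pm W(h)\Omega_\circ\doteq\lim_{t\to\pm\infty}e^{itL}W(e^{-it\ell}h)\Omega\,,\qquad h\in\h\,,
\end{equation}
exist and define isometries with $e^{itL}\sW_\pm=\sW_\pm e^{itL_\circ}$. The limits $\gamma_\pm(A)$ exist for all $A\in\M$, and $\gamma_\pm(A)\Omega=\sW_\pm A\Omega_\circ$. The map $\gamma_\pm$ is an isomorphism of $\M$ onto a von Neumann subalgebra $\N_\pm$. The four statements ``$\N_\pm=\M$'' and ``$\sW_\pm$ is unitary'' are equivalent.
\end{proposition}

\begin{proof}
Let $h$ be a trigonometric polynomial and $h_t=e^{-it\ell}h$. Then $k_t=0$, and $F_t$ is the restriction of a solution of the Klein--Gordon equation to the boosted circle, on which $x_0=\sinh t\cos\theta$. With $x_0=\sinh\tau$, the finitely many Fourier modes of this solution obey $y''+\tanh\tau\,y'+(m^2+k^2\cosh^{-2}\tau)y=0$. They are therefore $O((1+|x_0|)^{-c})$ for some $0<c\le1$. Hence $F_t$ is bounded and $|\cos\theta\,F_t|\le Ce^{-c|t|}$. So $\|(V^{F_t}-V)\Omega\|$ is integrable in $t$, and the limit exists. It extends to all $h\in\h$ by Lemma~\ref{l:vac}~$i.)$. As $h_t\to0$ weakly, $\langle\Omega,W(h_t)\Omega\rangle\to e^{-\|h\|^2/2}$, which gives isometry. The intertwining relation is clear.

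For $h\in\h(I_+)$, convergence on $\Omega$ implies convergence on $\M'\Omega$, so $\gamma_\pm(W(h))$ exists. The set $\{e^{itL_\circ}\Omega\}$ is tight. Kaplansky's density theorem and Lemma~\ref{l:tight}~$ii.)$ therefore extend the convergence to $\M$. The homomorphism $\gamma_\pm$ carries one faithful normal state into another, so it is normal and injective.

The algebra $\N_\pm$ is invariant under the modular group $\alpha$. By Takesaki's theorem \cite[Theorem IX.4.2]{Ta} there is a conditional expectation $E_\pm\colon\M\to\N_\pm$, commuting with $\alpha$, such that
\begin{equation}\label{e:E}
E_\pm(A)\Omega=\sW_\pm\sW_\pm^*A\Omega\,.
\end{equation}
Thus $\sW_\pm$ is unitary if and only if $\N_\pm=\M$. Complex conjugation on $\cH$ preserves $\Omega$, $L$, $L_\circ$ and $\M$, and so it exchanges the two signs.
\end{proof}

If these statements hold, we call the model \emph{asymptotically complete}.

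\subsection{The currents on the horizon}
With $\tanh\chi=\sin\theta$, the metric of the wedge is $({\rm d}t^2-{\rm d}\chi^2)/\cosh^2\chi$. For $f=(f_1,f_2)\in C_0^\infty(\R,\R^2)$ consider the massless wave and its Cauchy data
\[
F_t=f_1(t+\chi)+f_2(t-\chi)\,,\qquad G_t=\dot F_t/\cos\theta\,,\qquad h_t(f)=G_t-i\omega F_t\,.
\]
As $t\to\pm\infty$, the support of the wave tends to the future or the past horizon.

\begin{proposition}\label{p:horizon}
The limits
\begin{equation}\label{e:horizon}
W_\pm(f)\doteq\slim_{t\to\pm\infty}\alpha_t\bigl(W(h_t(f))\bigr)
\end{equation}
exist and satisfy the Weyl relations of two chiral currents. Moreover,
\[
\langle\Omega,W_\pm(f)\Omega\rangle=\exp\Bigl(-\frac1{4\pi}\int k\coth(\pi k)\,|\hat f(k)|^2\,{\rm d}k\Bigr)\,,
\]
where $\hat f(k)=\int e^{ikv}f(v)\,{\rm d}v$. The operators $W_\pm(f)$ generate $\N_\pm$. In particular, asymptotic completeness does not depend on the reference mass.
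\end{proposition}

\begin{proof}
By \eqref{e:omega},
\begin{equation}\label{e:source}
\dot h_t+i\ell h_t=m^2\cos\theta\,F_t\,,
\end{equation}
and this vector is $O(e^{-|t|})$. So $h_\pm(f)=\lim e^{it\ell}h_t(f)$ exists in $\h(I_+)$, and $W_\pm(f)=\gamma_\pm(W(h_\pm(f)))$. The maps $h_\pm$ preserve the symplectic form of the massless waves, and they turn translations of $f$ into boosts.

By \eqref{e:standard}, the spectral measure of $\ell$ in a vector of $\h(I_+)$ satisfies ${\rm d}\mu(-k)=e^{-2\pi k}{\rm d}\mu(k)$. It is thus determined by the symplectic form. For $h_\pm(f)$ we find
\[
{\rm d}\mu(k)=\frac1\pi\,\frac{k}{1-e^{-2\pi k}}\,|\hat f(k)|^2\,{\rm d}k\,.
\]
This gives the expectation values. It also shows that $\ell$ has Lebesgue spectrum of multiplicity two on the closed complex span of the $h_\pm(f)$. This span is therefore all of $\h$. The algebraic span is invariant under $e^{it\ell}$, so it is a core for $e^{-\pi\ell}$. By \eqref{e:standard}, the $h_\pm(f)$ are then dense in $\h(I_+)$.
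\end{proof}

\section{The decoupling of distant modes}\label{s:dec}

From now on the reference mass satisfies $m\ge1$. We introduce a variable $x$ on the one-particle space which increases at unit speed under the free dynamics. The interaction will be seen to involve essentially only the modes near $x=0$.

\begin{lemma}\label{l:x}
One can identify $\h$ with $L^2(\R,{\rm d}x;\C^2)$ in such a way that $\ell=-i\partial_x$ and the following statements hold.
\begin{itemize}
\item[$i.)$] $\|e^{|x|/4}h\|\le Cm\,\|(1+|K|)h\|$.
\item[$ii.)$] If $H$ lies in the Sobolev space $H^1(\R)$, then $H'=g_1+g_2$ with $g_1\in\h(I_+)$, $g_2\in\h(I_-)$ and $\|g_i\|\le C\|H\|_{H^1}$.
\item[$iii.)$] For $R\ge1$ there is a linear map $h\mapsto h^R$ such that $h^R$ is supported in $[-R,R]$ and $h-h^R=H'$, with $\|H\|_{H^1}\le Ce^{-R/4}\|e^{|x|/4}h\|$.
\end{itemize}
\end{lemma}

\begin{proof}
The principal series acts on $L^2$ of a circle, where $K$ generates rotations \cite[Sects.~3.4 and 6.4]{BJM}. The non-compact picture is given by
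\[
\tilde h(y)=c\,(1+y^2)^{-1/2-i\sqrt{m^2-1/4}}\;h(2\arctan y)\,.
\]
The boosts dilate $y$, and hence they dilate $D=-i\partial_y$. We take $x=\pm\log|D|$, with the sign for which $e^{-it\ell}$ increases $x$. Differentiation gives $\|D\tilde h\|\le Cm\|(1+|K|)h\|$. Sobolev's inequality gives $\||D|^{-1/4}\tilde h\|_2\le C\|\tilde h\|_{4/3}\le C\|h\|_\infty\le C\|(1+|K|)h\|$. This proves $i.)$.

For $ii.)$ we use the cutting projection of modular theory (cf.~\cite{CLR}). Put
\[
g_1=(1-e^{-2\pi\ell})^{-1}\,i\ell\,\bigl(H-e^{-\pi\ell}jH\bigr)\,,
\]
and define $g_2$ by the same formula with $\pi$ replaced by $-\pi$. The multipliers are $O(1+|\ell|)$. One checks directly that $g_1+g_2=i\ell H$ and that \eqref{e:standard} holds.

For $iii.)$ let $\vartheta$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$, and take
\[
H(x)=\vartheta(-x-R)\int_{-\infty}^xh\;-\;\vartheta(x-R)\int_x^\infty h\,.\qedhere
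\]
\end{proof}

Let $h$ be smooth and write $h-h^R=g_1+g_2$ as above. The Weyl relations give
\begin{equation}\label{e:weyl}
\|(W(h)-W(h^R))\psi\|\le\|h\|\,\|h-h^R\|\,\|\psi\|+\|\Phi_F(g_1)\psi\|+\|\Phi_F(g_2)\psi\|\,.
\end{equation}
The point is that the two fields on the right are affiliated with $\M$ and $\M'$. Let $\mathfrak A_c$ be the linear span of the $W(h)$ with $h$ compactly supported in $x$. Kaplansky's theorem, Lemma~\ref{l:tight} and \eqref{e:weyl} imply the following.

\begin{corollary}\label{c:approx}
Let $A\in\M+\M'$, let $\mathcal T$ be tight and let $\epsilon>0$. There is an $A_1\in\mathfrak A_c$, self-adjoint if $A$ is, with $\|(A-A_1)\psi\|\le\epsilon$ for all $\psi\in\mathcal T$.
\end{corollary}

For a closed complex subspace $\f\subset\h$ let $\B(\f)$ be the algebra of all bounded operators on the first factor of $\cH=\Gamma(\f)\otimes\Gamma(\f^\perp)$. For an interval $I$ of the $x$-axis we write $\B(I)$ for $\B(L^2(I))$. Note that $e^{isL_\circ}\B(I)e^{-isL_\circ}=\B(I-s)$.

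\begin{proposition}\label{p:VR}
For $R\ge1$ there is a self-adjoint $V_R\in\B([-R,R])$ such that, for all dominated $\psi$,
\[
\|(V-V_R)\psi\|\le Cm^2e^{-\delta R}\,|\psi|\,,\qquad
\limsup_{t\to\infty}\|(V-V_R)e^{-itL}\psi\|\le Cm^2e^{-\delta R}\,\|\psi\|\,.
\]
For $V$ itself, both bounds hold with the constant $Cm^{-\delta}$.
\end{proposition}

\begin{proof}
The last statement follows from Lemmas~\ref{l:tight}~$i.)$ and~\ref{l:vac}. Write the integrand of $V^\kappa(I_\pm)$ as an ordinary polynomial in $\varphi(\rho_{\kappa,\theta})$, and replace this variable by $\kappa\sin(\varphi(\rho_{\kappa,\theta})/\kappa)$. The result differs from $V(I_\pm)$ by an operator $Y$, affiliated with $\M$ or $\M'$, with $\|Y\Omega\|\le Cm\kappa^{-\delta}$. It is an integral of Weyl operators $W(k\rho_{\kappa,\theta}/\kappa)$, $|k|\le n$, with total weight at most $Cm\kappa^{n+1}$.

We define $V_R$ by replacing each $W(h)$ in these integrals by $W(h^R)$. The vectors $h$ satisfy $\|h\|\le C$ and $\|Kh\|\le C\kappa$. We apply Lemma~\ref{l:tight}~$i.)$ to $Y$ and to the right hand side of \eqref{e:weyl}, using Lemmas~\ref{l:vac}~$i.)$ and~\ref{l:x}. This gives both bounds, with the constant $Cm\kappa^{-\delta}+Cm^2\kappa^{n+2}e^{-R/4}$. Now choose $\kappa=2e^{R/(4n+12)}$ and decrease $\delta$.
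\end{proof}

Let $\mathbb U(s)\doteq e^{isL_\circ}e^{-isL}$. Given a piecewise constant family $V^{(s)}$ of bounded self-adjoint operators, let $Z(s_1,s_0)$ be the unitary propagator generated by $e^{isL_\circ}V^{(s)}e^{-isL_\circ}$. For dominated $\psi$, Duhamel's formula gives
\begin{equation}\label{e:duhamel}
\|\mathbb U(s_1)\psi-Z(s_1,s_0)\mathbb U(s_0)\psi\|\le\int_{s_0}^{s_1}\|(V-V^{(s)})e^{-isL}\psi\|\,{\rm d}s\,.
\end{equation}
(One first takes $\psi\in\sD(L)$, and then removes this restriction by smoothing in time.) Let $\Pi_R$ be the projection onto the vectors with no particles in $x<-R$, and let $\Pi_R^\perp=1-\Pi_R$.

\begin{lemma}\label{l:dec}\quad
\begin{itemize}
\item[$i.)$] Let $V^{(s)}\in\B([-R-|s|,\infty))$ for $s\le0$. For dominated $\psi$ and $t\ge0$,
\[
\|\Pi_R^\perp e^{-itL}\psi\|\le\|\Pi_{R+t}^\perp\psi\|+\int_{-t}^0\|(V-V^{(s)})e^{-i(t+s)L}\psi\|\,{\rm d}s\,.
\]
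\item[$ii.)$] Suppose that for all large $s$ there is a unitary $Z_s\in\B(\f)$ with $\|(\mathbb U(s)-Z_s)\psi\|\le\epsilon$ and $\|(\mathbb U(s)-Z_s)\Omega\|\le\epsilon$. Then every contraction $Y\in\B(\f^\perp)$ satisfies
\[
\dist(\psi,\Ran\sW_+)\le2\epsilon+\|\psi-Y\Omega\|\,.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $i.)$ apply \eqref{e:duhamel} to $e^{-itL}\psi$ on $[-t,0]$. The propagator lies in $\B([-R,\infty))$, so it commutes with $\Pi_R$. Moreover, $\Pi_Re^{-itL_\circ}=e^{-itL_\circ}\Pi_{R+t}$.

For $ii.)$ we may assume, by Kaplansky's theorem, that $Y$ is a finite linear combination of Weyl operators. As $Y$ commutes with $Z_s$,
\[
\|\psi-\mathbb U(s)^*Y\mathbb U(s)\Omega\|\le2\epsilon+\|\psi-Y\Omega\|\,.
\]
By \eqref{e:wave}, $\mathbb U(s)^*Y\mathbb U(s)\Omega\to\sW_+Y\Omega_\circ$.
\end{proof}

\section{Asymptotic completeness for large mass}\label{s:large}

For large mass, the interaction in the past acts essentially on the modes with $x>0$, and the interaction in the future on those with $x<0$.

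\begin{theorem}\label{t:large}
The model of mass $m$ is asymptotically complete for all sufficiently large $m$.
\end{theorem}

\begin{proof}
We use the reference mass $m$. Let $V^{(s)}=0$ for $|s|\le1+3\delta^{-1}\log m$, and $V^{(s)}=V_{\lfloor|s|\rfloor}$ otherwise. Let $\epsilon_m$ be the integral over $s\in\R$ of the constants which Proposition~\ref{p:VR} provides for $V-V^{(s)}$. Then
\[
\epsilon_m\le Cm^{-\delta}(1+\log m)+Cm^{-1}\,,
\]
and we take $m$ so large that $\epsilon_m<1/5$.

Let $\psi$ be a dominated unit vector, and let $\psi_t=e^{-itL}\psi$. We use the second bound of Proposition~\ref{p:VR} under the integral sign; the first bound supplies an integrable majorant. Lemma~\ref{l:dec}~$i.)$, with $R=0$, gives
\[
\limsup_{t\to\infty}\|\Pi_0^\perp\psi_t\|\le\epsilon_m\,,\qquad\text{and in particular}\quad\|\Pi_0^\perp\Omega\|\le\epsilon_m\,.
\]
Let $\f=L^2(-\infty,0)$, and write $\Pi_0\psi_t=\Omega_\circ\otimes y_t$ and $\Pi_0\Omega=\Omega_\circ\otimes y$. The contraction $Y_t=1\otimes|y_t\rangle\langle y|$ lies in $\B(\f^\perp)$, and
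\[
\|\psi_t-Y_t\Omega\|\le\|\Pi_0^\perp\psi_t\|+(1-\|y\|^2)+\|\Pi_0^\perp\Omega\|\le3\epsilon_m+o(1)\,.
\]
For $s\ge0$ we have $Z(s,0)\in\B(\f)$. By \eqref{e:duhamel}, the hypothesis of Lemma~\ref{l:dec}~$ii.)$ holds for $\psi_t$ with $\epsilon=\epsilon_m+o(1)$. The range of $\sW_+$ is invariant under $e^{itL}$, so
\[
\dist(\psi,\Ran\sW_+)=\lim_{t\to\infty}\dist(\psi_t,\Ran\sW_+)\le5\epsilon_m\,.
\]
This bound does not involve $|\psi|$. Hence the projection $1-\sW_+\sW_+^*$ has norm less than one, and it vanishes.
\end{proof}

\section{Raising the mass with coherent pulses}\label{s:pulse}

From now on the reference mass is one. The objects $L$, $\alpha$, $\Omega$, $\N_\pm$ belong to the given model. We fix an $m$ as in Theorem~\ref{t:large} and denote the corresponding objects for the model of mass $m$ by $L^\sharp$, $\alpha^\sharp$, $\Omega^\sharp$, $\N^\sharp_\pm$. Thus $\N^\sharp_\pm=\M$. On $I_+$ the two interactions differ by $\wick{\varphi^2}(g^\sharp)$, where $g^\sharp\doteq\frac12(m^2-1)\cos\theta$.

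\subsection{Time-dependent mass terms}
For a real measurable function $Y$ of the field on $I_+$, and for $\psi=A\Omega\in\sD(L)$ with $A\in\M$, we set
\[
\|Y\|_e\doteq\inf\{c>0\mid\|e^{|Y|/c}\Omega\|\le2\}\,,\qquad\|\psi\|_E\doteq\|A\|+\|L\psi\|\,.
\]
Both are norms; the first is an Orlicz norm.

\begin{lemma}\label{l:orlicz}\quad
\begin{itemize}
\item[$i.)$] $\|Y\psi\|\le C_1\|Y\|_e\|\psi\|_E$, with a numerical constant $C_1$.
\item[$ii.)$] For real $g\in L^2(I_+)$ we have $\|\wick{\varphi^2}(g)\|_e\le C\|g\|_2$. Moreover, $\wick{\varphi^2}(g)$ is a limit of bounded functions in the norm $\|\cdot\|_e$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\|Y\|_e=\|\psi\|_E=1$. Let $0\le F\le1$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. By \eqref{e:cut}, $F(L-\lambda)\psi=A'\Omega$ with $\|A'\|\le Ce^{\pi\lambda}$. Also $\|1_{|Y|>y}\Omega\|\le2e^{-y}$. Choosing $\lambda=y/2\pi$, we get
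\[
\|1_{|Y|>y}\psi\|\le\|1_{L>y/2\pi}\psi\|+Ce^{-y/2}\,.
\]
Squaring and integrating against $2y\,{\rm d}y$ proves $i.)$.

An element $Y$ of the second Wiener chaos has $e^{|Y|}$ close to $1$ in $L^4$ if $\|Y\|_2$ is small. Since $\Omega\in L^4$, the bound in $ii.)$ follows. For the last statement it suffices, by dominated convergence, to show that $Y=\wick{\varphi^2}(g)$ has $\int e^{\lambda|Y|}{\rm d}\nu<\infty$ for \emph{every} $\lambda$.

Let $\Phi_l$ be the projection of $\Phi$ onto the spherical harmonics of degree at most $l$. Then $|Y|\le C_l(1+\|\Phi_l\|_{L^2}^2)+|Y'|$, where $Y'$ lies in the second chaos and $\|Y'\|_2\to0$ as $l\to\infty$. For $l'\ge l$,
\[
\|\Phi_l\|_{L^2}^2\le\|\Phi_{l'}\|_{L^2}^2=\int_{S^2}\wick{\Phi^2}+Y''+C_{l'}\,,
\]
where $Y''$ lies in the second chaos and $\|Y''\|_2\to0$ as $l'\to\infty$. Choose first $l$ and then $l'$ such that $e^{\lambda|Y'|}$ and $e^{\lambda C_l|Y''|}$ lie in $L^3(\nu_1)$. As $n\ge4$, the function $\exp(\lambda C_l\int\wick{\Phi^2}-Q(S^2))$ lies in $L^3(\nu_1)$ by Nelson's estimate. H\"older's inequality completes the proof.
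\end{proof}

By a \emph{profile} we mean an integrable map $t\mapsto g(t)$ of bounded variation, with values in the real space $L^2(I_+)$. We now define the time-ordered exponential of $-i\int\alpha_t(\wick{\varphi^2}(g(t)))\,{\rm d}t$.

\begin{proposition}\label{p:S}
To each profile $g$ one can assign a unitary $S[g]\in\M$ with the following properties.
\begin{itemize}
\item[$i.)$] For any two profiles $g$ and $\tilde g$,
\[
\|S[g]\psi\|_E\le C\|\psi\|_E\,,\qquad\|(S[g]-S[\tilde g])\psi\|\le C\|\psi\|_E\int\|g(t)-\tilde g(t)\|_2\,{\rm d}t\,,
\]
and likewise for the adjoints. Here $C$ depends only on a compact set containing the range of $g$, and on a bound for the variation of $g$.
\item[$ii.)$] $S[g(\cdot-t)]=\alpha_t(S[g])$. If $g$ vanishes before some time and $\tilde g$ vanishes after it, then $S[g+\tilde g]=S[g]S[\tilde g]$.
\item[$iii.)$] $\Ad S[1_{[-\tau,0]}\,g^\sharp]\circ\alpha_{-\tau}=\alpha^\sharp_{-\tau}$ on $\M$, for $\tau\ge0$.
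\end{itemize}
\end{proposition}

\begin{proof}
Let $t\mapsto Y(t)$ be a step function of compact support, whose values are bounded real functions of the field on $I_+$. Let $u_t\in\M$ solve $i\dot u_t=\alpha_t(Y(t))u_t$ with $u_{-\infty}=1$, and set $S_Y=u_{+\infty}$. The vector $\psi_t=e^{-itL}u_t\psi$ solves $i\dot\psi_t=(L+Y(t))\psi_t$. If $\psi=A\Omega$, then $\psi_t=A_t\Omega$ with $\|A_t\|=\|A\|$.

Assume that each $Y(t)$ lies within $\|\cdot\|_e$-distance $1/(2C_1)$ of a function bounded by~$b$. Lemma~\ref{l:orlicz}~$i.)$ then gives
\[
\|\psi_t\|_E\le2\|(L+Y(t))\psi_t\|+2(1+b)\|A\|\,.
\]
The norm $\|(L+Y(t))\psi_t\|$ is constant between the jumps of $Y$. At a jump $\Delta Y$ it grows by at most $C_1\|\Delta Y\|_e\|\psi_t\|_E$. By Gronwall's inequality,
\begin{equation}\label{e:energy}
\sup_t\|\psi_t\|_E\le C\|\psi\|_E\,,
\end{equation}
where $C$ depends only on $b$ and the variation of $Y$. Duhamel's formula now gives $\|(S_Y-S_{\tilde Y})\psi\|\le C\|\psi\|_E\int\|Y-\tilde Y\|_e\,{\rm d}t$. Running time backwards yields the same bounds for the adjoints.

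By Lemma~\ref{l:orlicz}~$ii.)$, $Y_g(t)\doteq\wick{\varphi^2}(g(t))$ is a limit of such step functions in the norm $\int\|\cdot\|_e\,{\rm d}t$. They can be chosen with uniformly bounded variation and, since the range of $g$ is precompact, with a common $b$. The unitaries $S_Y$ and their adjoints then converge strongly. The limit $S[g]$ satisfies $i.)$ and $ii.)$.

For $iii.)$, let $Y_k$ be truncations of $\wick{\varphi^2}(g^\sharp)$, and let $Y_k'\in\M'$ be truncations of the corresponding term on $I_-$. The vectors in $\sD(L^\sharp)$ which are dominated with respect to $\Omega^\sharp$ form a dense invariant set, and hence a core for $L^\sharp$. As in Lemma~\ref{l:der}, they lie in $\sD(L_\circ)$ and in the domains of the Wick polynomials on $I_\pm$. On this core $L+Y_k+Y_k'\to L^\sharp$, so the unitary groups converge strongly. On $\M$ the automorphism $\Ad e^{-i\tau(L+Y_k+Y_k')}$ equals $\Ad S_{1_{[-\tau,0]}Y_k}\circ\alpha_{-\tau}$, and $iii.)$ follows.
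\end{proof}

\subsection{Pulses}
A mass term which travels at the speed of light can be produced by the horizon fields.

\begin{theorem}\label{t:pulse}
Let $0\le b\in C_0^\infty(\R)$ and $g(t)=\cos\theta\;b(t+\chi)^{n-2}$. Then $S[g]$ is the strong limit of a sequence of unitaries of the form $e^{i\beta}\,W_+(f)^*W_-(f)$ with $\beta\in\R$.
\end{theorem}

\begin{proof}
Let $p(\lambda)=\sP_*(\lambda)+\frac12\lambda^2$, with leading coefficient $p_n>0$. By \eqref{e:source}, the operator $\Phi_F(k_t)+V^{F_t}-V$ which Lemma~\ref{l:der} assigns to $h_t(f)$ is
\[
Y_f(t)=\sum_{k=1}^{n-1}\frac1{k!}\,\wick{p^{(k)}(\varphi)}\,(\cos\theta\,F_t^k)\,.
\]
Here and below we drop real multiples of the identity. They are integrable in $t$ and contribute only to $\beta$.

We first show that $\int\|(Y_f(t)-Y_g(t))\Omega\|\,{\rm d}t$ can be made arbitrarily small. Given $\eta>0$, choose a smooth real function $\zeta$ with $\zeta(v+\frac12)=-\zeta(v)$ and
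\[
p_n\binom n2\int_0^1\zeta^{n-2}=1\,,\qquad\int_0^1\zeta^k\le\eta\quad\text{for even $k$ with }2\le k<n-2\,.
\]
A train of high, narrow spikes has these properties, and its odd moments vanish. Take $f=(f_1,0)$ with $f_1(v)=b(v)\zeta(\varkappa v)$. As $\varkappa\to\infty$,
\[
\cos\theta\,F_t^k\to\cos\theta\;b(t+\chi)^k\int_0^1\zeta^k\quad\text{weakly in }L^2(I_+)\,,
\]
and the norms are $O(e^{-|t|})$ uniformly in $\varkappa$. The polynomial $p$ has no term of degree $n-1$, so $p^{(n-2)}(\lambda)/(n-2)!=p_n\binom n2\lambda^2+\text{const}$. Lemma~\ref{l:vac}~$ii.)$ and dominated convergence give
\[
\limsup_{\varkappa\to\infty}\int\|(Y_f(t)-Y_g(t))\Omega\|\,{\rm d}t\le C\eta\,.
\]

Now let $Y$ be one of the step functions which approximate $Y_g$ in the previous proof. Let $\psi_t$ be the corresponding solution with $\psi=\Omega$, and set $\xi_t=e^{-L^2/\lambda}\psi_t$. Then $\|\xi_t\|_E\le\|\psi_t\|_E\le C$ by \eqref{e:energy}, and $|\xi_t|\le C_\lambda$ by \eqref{e:cut}. We differentiate $e^{itL}W(h_t(f))\xi_t$ with the help of Lemma~\ref{l:der}. After removing a phase, the derivative has the norm $\|Y_f\xi_t-e^{-L^2/\lambda}Y\psi_t\|$. Integration over $\R$ gives
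\begin{align*}
\|e^{-i\beta}W_+(f)e^{-L^2/\lambda}S_Y\Omega-W_-(f)\Omega\|
&\le C\int\|Y_g-Y\|_e\,{\rm d}t+\int\|[Y,e^{-L^2/\lambda}]\psi_t\|\,{\rm d}t\\
&\quad+C_\lambda\int\|(Y_f-Y_g)\Omega\|\,{\rm d}t\,.
\end{align*}
Choose $Y$ such that the first term and $\|(S_Y-S[g])\Omega\|$ are small. Then choose $\lambda$ such that the second term and $\|(1-e^{-L^2/\lambda})S_Y\Omega\|$ are small. Finally choose $f$ such that the third term is small. This proves convergence on $\Omega$, and hence on the dense set $\M'\Omega$.
\end{proof}

\section{Asymptotic completeness for arbitrary coupling}\label{s:all}

We follow an observable from the remote past through a long pulse. This requires a class of sequences which is stable under both dynamics, and under the unitaries which switch the pulse on and off.

\subsection{Admissible sequences}

\begin{definition}
A set of vectors is \emph{admissible} if it is tight and $\Pi_R^\perp\to0$ uniformly on it as $R\to\infty$. A bounded sequence $(B_j)$ in $\M$ is \emph{admissible} if the set $\{B_j\Omega\}$ is. It is \emph{central} if $[A,B_j]\to0$ strongly for every $A\in\M$.
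\end{definition}

\begin{lemma}\label{l:adm}
Let $(B_j)$ be admissible. Then $\{B_j\xi\}$ is admissible for every $\xi\in\cH$. For $A_1,A_2\in\M$ and $t_j\ge0$, the sequences $(A_1B_jA_2)$, $(\alpha_{-t_j}(B_j))$ and $(\alpha^\sharp_{-t_j}(B_j))$ are admissible.
\end{lemma}

\begin{proof}
We have $\|\Pi_R^\perp W(h)\psi\|\le\|\Pi_R^\perp\psi\|+\|1_{x<-R}\,h\|\,\|\psi\|$. Together with Corollary~\ref{c:approx} and Lemma~\ref{l:tight}~$iii.)$, this shows that elements of $\M$ and $\M'$ map admissible sets to admissible sets. Approximating $\xi$ by vectors $A'\Omega$ proves the first claim, and the claim on $(A_1B_jA_2)$ follows. The same argument shows that $\Omega$ can be replaced by $\Omega^\sharp$ in the definition.

It remains to show that $\bigcup_{t\ge0}e^{-itL}\mathcal T$ is admissible if $\mathcal T$ is, and the same for $L^\sharp$. This set is tight. Approximate $\psi\in\mathcal T$ within $\epsilon$ by a vector $\psi'$ with $|\psi'|\le C_\epsilon$. Lemma~\ref{l:dec}~$i.)$, with $V^{(s)}=V_{\lfloor R+|s|\rfloor}$, gives
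\[
\|\Pi_R^\perp e^{-itL}\psi\|\le2\epsilon+\|\Pi_R^\perp\psi\|+CC_\epsilon e^{-\delta R}\,.
\]
The argument applies to any polynomial, and hence to $L^\sharp$.
\end{proof}

\begin{lemma}\label{l:central}
Let $(B_j)$ be admissible, let $\tau_j\to\infty$ and let $A\in\N_-$. Then $[A,\alpha_{-\tau_j}(B_j)]\to0$ strongly. The same holds for the model of mass $m$, so that $(\alpha^\sharp_{-\tau_j}(B_j))$ is central.
\end{lemma}

\begin{proof}
A bounded sequence in $\M$ tends to zero strongly if it does so on $\Omega$, or on $\Omega_\circ$. The claim is therefore equivalent to $[\alpha_{\tau_j}(A),B_j]\Omega_\circ\to0$. Let $A=\gamma_-(A_0)$. Then $\alpha_\tau(A)-\alpha^\circ_\tau(A_0)\to0$ strongly as $\tau\to\infty$. By tightness it suffices to consider $[\alpha^\circ_{\tau_j}(A_0),B_j]\Omega_\circ$.

Choose $A'\in\M'$ such that $D=A_0-A'$ satisfies $\|D\Omega_\circ\|\le\epsilon$. The vector in question is
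\[
\alpha^\circ_{\tau_j}(D)B_j\Omega_\circ-B_j\,\alpha^\circ_{\tau_j}(D)\Omega_\circ\,,
\]
and the second term is $O(\epsilon)$. Let $D_1\in\mathfrak A_c$ approximate $D$ within $\epsilon$ on the tight set $\{\Omega_\circ\}\cup\{e^{-i\tau_jL_\circ}B_j\Omega_\circ\}$. For each $R$ we have $\alpha^\circ_{\tau_j}(D_1)\in\B((-\infty,-R))$ once $j$ is large. By admissibility,
\[
\|\alpha^\circ_{\tau_j}(D_1)B_j\Omega_\circ\|=\|D_1\Omega_\circ\|\,\|B_j\Omega_\circ\|+o(1)\,.
\]
So the first term is $O(\epsilon)+o(1)$.
\end{proof}

\begin{lemma}\label{l:out}
Let $(B_j)$ be admissible and central, and let $B_j^*B_j\to1$ weakly. Then $\dist(B_j\Omega,\Ran\sW_+)\to0$.
\end{lemma}

\begin{proof}
Let $\psi_j=B_j\Omega$. The hypotheses give $\langle\psi_j,AA'\psi_j\rangle\to\langle\Omega,AA'\Omega\rangle$ for $A\in\M$ and $A'\in\M'$. Hence
\begin{equation}\label{e:char}
\langle\psi_j,W(h)\psi_j\rangle\to\langle\Omega,W(h)\Omega\rangle
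\end{equation}
for $h\in\h(I_+)+\h(I_-)$. We extend this to every $h$ of compact support in $x$. The function $h-e^{it\ell}h$ is the derivative of an $H^1$-function, so \eqref{e:char} holds for it by Lemma~\ref{l:x}~$ii.)$. Uniformly for $\psi$ in an admissible set,
\[
\lim_{t\to\infty}\langle\psi,W(h-e^{it\ell}h)\psi\rangle=e^{-\|h\|^2/2}\langle\psi,W(h)\psi\rangle\,.
\]
So \eqref{e:char} holds for $h$.

Let $\epsilon>0$, let $\mathcal T=\{\Omega\}\cup\{\psi_j\}$, and take $V^{(s)}=V_{\lfloor s/2\rfloor}$. By \eqref{e:duhamel}, Proposition~\ref{p:VR} and admissibility, there is an $s_0\ge2$ such that
\[
\|(\mathbb U(s)-Z(s,s_0)\mathbb U(s_0))\psi\|\le\epsilon\,,\qquad\|\Pi^\perp_{s_0/2}\psi\|\le\epsilon
\]
for all $s\ge s_0$ and $\psi\in\mathcal T$. Note that $Z(s,s_0)\in\B((-\infty,-s_0/2])$.

By Connes' cocycle theorem \cite[Theorem VIII.3.3]{Ta}, $\Ad\mathbb U(s_0)$ is inner on $\M$. Hence $\mathbb U(s_0)=e^{iA}$ with a self-adjoint $A\in\M+\M'$. Let $A_1=A_1^*\in\mathfrak A_c$ approximate $A$ within $\epsilon$ on the tight set $\bigcup_{0\le s\le1}e^{isA}\mathcal T$. Then $e^{iA_1}$ approximates $\mathbb U(s_0)$ within $\epsilon$ on $\mathcal T$. Only finitely many functions $h$ occur in $A_1$. Let $\f_1$ be the complex span of their restrictions to $x>-s_0/2$, and let
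\[
\f=L^2(-\infty,-s_0/2)\oplus\f_1\,.
\]
The unitaries $Z_s=Z(s,s_0)e^{iA_1}$ lie in $\B(\f)$ and approximate $\mathbb U(s)$ within $2\epsilon$ on $\mathcal T$.

As $\f_1$ is finite-dimensional, \eqref{e:char} implies that the density matrices of the $\psi_j$ on $\Gamma(\f_1)$ converge in trace norm to that of $\Omega$.\footnote{This is the quantum L\'evy theorem \cite{CH}. Rank-one operators between coherent vectors are Gaussian integrals of Weyl operators, so the density matrices converge weakly. Since they are positive and their traces converge, they converge in trace norm.} On the other factor of $\Gamma(\f)$ all these vectors are within $\epsilon$ of the Fock vacuum, which is a pure state. So for large $j$ the density matrices $\varrho_j$ and $\varrho$ of $\psi_j$ and $\Omega$ on $\Gamma(\f)$ satisfy $\|\varrho_j-\varrho\|_1\le C\epsilon$, with a numerical constant $C$.

View $\psi_j$ and $\Omega$ as Hilbert--Schmidt operators, with polar decompositions $\varrho_j^{1/2}v_j$ and $\varrho^{1/2}v$. Right multiplication by $v^*v_j$ is a contraction $Y_j\in\B(\f^\perp)$. The Powers--St\o rmer inequality \cite{PS} gives
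\[
\|\psi_j-Y_j\Omega\|^2\le\|\varrho_j^{1/2}-\varrho^{1/2}\|_2^2\le\|\varrho_j-\varrho\|_1\le C\epsilon\,.
\]
Lemma~\ref{l:dec}~$ii.)$ completes the proof.
\end{proof}

\subsection{The completeness theorem}

\begin{theorem}\label{t:all}
The $\sP(\varphi)_2$ model on de Sitter space is asymptotically complete.
\end{theorem}

\begin{proof}
Suppose that $\N_+\ne\M$. Take an element of $\M\setminus\N_+$ which is analytic for $\alpha$, subtract its conditional expectation and normalise. We obtain an analytic $X\in\M$ with
\[
E_+(X)=0\,,\qquad\|X\Omega\|=1\,.
\]
Let $X_T=\alpha_{-T}(X)$, and let $e=\sW_+\sW_+^*$.

\emph{(Part I: A pulse preserves orthogonality).}
Let $\sigma$ be the $(n-2)$-th power of a smooth non-decreasing function which equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For $\tau\ge2$ set
\[
g_\tau(t)=g^\sharp\,\sigma(t+\chi+\tau)\,\sigma(-t-\chi)\,,\qquad S_\tau=S[g_\tau]\,.
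\]
This pulse raises the mass to $m$ for a time of about $\tau$. As $W_+(f)\in\N_+$, equation \eqref{e:E} gives $e\,W_+(f)^*X_TW_+(f)\Omega=0$. By Lemma~\ref{l:central}, $[W_-(f),X_T]\to0$ strongly as $T\to\infty$. Hence $e\,uX_Tu^*\Omega\to0$ for $u=W_+(f)^*W_-(f)$.

By Theorem~\ref{t:pulse}, such unitaries converge strongly to $S_\tau$, up to phases. Their adjoints then converge as well. The set $\{X_TS_\tau^*\Omega\mid T\ge0\}$ is tight by Lemma~\ref{l:adm}. So $uX_Tu^*\Omega$ converges uniformly in $T$, and
\begin{equation}\label{e:orth}
\lim_{T\to\infty}e\,S_\tau X_TS_\tau^*\Omega=0\qquad\text{for every }\tau\,.
\end{equation}

\emph{(Part II: Factorisation of the pulse).}
For $t_0\ge1$ and $\tau\ge2t_0$ let
\begin{gather*}
g_{\rm on}(t)=1_{|t|\le t_0}\,g^\sharp\sigma(t+\chi)\,,\qquad g_{\rm off}(t)=1_{|t|\le t_0}\,g^\sharp\sigma(-t-\chi)\,,\\
\tilde g_\tau=g_{\rm on}(\cdot+\tau)+1_{[-\tau+t_0,-t_0]}\,g^\sharp+g_{\rm off}\,,\qquad\tilde S_\tau=S[\tilde g_\tau]\,.
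\end{gather*}
Since $\cos\theta\le2e^{-|\chi|}$, we have $\int\|g_\tau-\tilde g_\tau\|_2\,{\rm d}t\le Ce^{-t_0}$. The profiles $g_\tau$ have uniformly bounded variation. Their values are bounded in $H^1(I_+)$, and so lie in one compact subset of $L^2(I_+)$. Moreover, $\|X_T\psi\|_E\le(\|X\|+\|[L,X]\|)\|\psi\|_E$. Proposition~\ref{p:S}~$i.)$ therefore gives
\[
\|(S_\tau X_TS_\tau^*-\tilde S_\tau X_T\tilde S_\tau^*)\Omega\|\le\|(S_\tau-\tilde S_\tau)X_TS_\tau^*\Omega\|+\|X\|\,\|(S_\tau^*-\tilde S_\tau^*)\Omega\|\le Ce^{-t_0}\,,
\]
uniformly in $\tau$ and $T$. Fix $t_0$ such that the right hand side is at most $1/4$. By Proposition~\ref{p:S}~$ii.)$ and~$iii.)$,
\begin{equation}\label{e:factor}
\tilde S_\tau X_T\tilde S_\tau^*=\Ad S[g_{\rm off}]\circ\alpha_{-t_0}\circ\alpha^\sharp_{-(\tau-2t_0)}\circ\alpha_{-t_0}\circ\Ad S[g_{\rm on}]\,(X_{T-\tau})\,.
\end{equation}

\emph{(Part III: A long pulse destroys orthogonality).}
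Let $\tau_j\to\infty$ and $B_j=\tilde S_{\tau_j}X_{T_j}\tilde S_{\tau_j}^*$. By \eqref{e:mixing}, $X_T^*X_T\to1$ weakly. In view of \eqref{e:orth} and the separability of $\cH$, we can choose $T_j\ge\tau_j$ so large that
\[
B_j^*B_j\to1\quad\text{weakly}\,,\qquad\|eB_j\Omega\|\le\tfrac12\,.
\]
By \eqref{e:factor} and Lemma~\ref{l:adm}, the sequence $(B_j)$ is admissible. By Lemma~\ref{l:central} it is central, because the fixed automorphism $\Ad S[g_{\rm off}]\circ\alpha_{-t_0}$ preserves centrality. Lemma~\ref{l:out} now gives $\|eB_j\Omega\|\to1$, a contradiction.
\end{proof}

Together with Propositions~\ref{p:wave} and~\ref{p:horizon}, this proves parts $i.)$ and $ii.)$ of the Main Theorem. Lemma~\ref{l:central} now applies to all of $\M$, so out-of-time-order commutators decay:

\begin{corollary}
For all $A,B\in\M$ we have $[\alpha_t(A),B]\to0$ strongly as $|t|\to\infty$.
\end{corollary}

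\section{The scattering operator}\label{s:S}

It remains to prove part $iii.)$ of the Main Theorem. Let $\Lambda(t)$ be the boosts and $R(s)$ the rotations. The elements $\Lambda_{t,s}=\Lambda(t)R(se^{-|t|})\Lambda(-t)$ converge as $t\to\pm\infty$ to the horospheric translations along the future and the past horizon, respectively. Let $G_\pm$ be the group generated by these limits and the boosts. The groups $G_+$ and $G_-$ together generate $SO_0(1,2)$.

\begin{proposition}\label{p:cov}
We have $U(\Lambda)\sW_\pm=\sW_\pm U_\circ(\Lambda)$ for $\Lambda\in G_\pm$. Consequently $\sS$ determines the triple $(\M,U,\Omega)$, and hence the net of local algebras, up to unitary equivalence.
\end{proposition}

\begin{proof}
The rotations are second quantised and fix $\Omega$. Hence
\[
U(\Lambda_{t,s})\,e^{itL}W(e^{-it\ell}h)\Omega=e^{itL}W\bigl(e^{-it\ell}u(\Lambda_{t,s})h\bigr)\Omega\,,
\]
and we let $t\to\pm\infty$. The unitary $\sW_-^*$ preserves $\M$ and maps $\Omega$ to $\Omega_\circ$. It turns $U$ into the representation which equals $U_\circ$ on $G_-$ and $\sS^*U_\circ\sS$ on $G_+$.
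\end{proof}

\begin{theorem}
The operator $\sS$ does not map the one-particle space $\h$ into itself.
\end{theorem}

\begin{proof}
By Proposition~\ref{p:horizon}, the spaces $\sW_\pm\h$ do not depend on the reference mass, which we take to be one. Suppose that $\sW_-\h\subset\sW_+\h$. By time reflection the two spaces coincide; call this space $\cH_1$. By Proposition~\ref{p:cov} it is invariant under $U$. Under $G_+$ it splits into two inequivalent irreducible parts, distinguished by the sign of the horospheric generator. They are exchanged by the reflection $\theta\mapsto-\theta$. Hence the Casimir operator $\mathcal C$ of $U$ is a scalar $\lambda_0$ on $\cH_1$. Let $P$ be the projection onto $\cH_1^\perp$.

Let $\varphi_k=\varphi(e^{ik\theta})$, and use the same notation for the other fields. Let $L_\pm$ be the complex combinations of boost generators in which $\cos\theta$ is replaced by $e^{\pm i\theta}$. On vectors of angular momentum $k$ they satisfy $L_\mp L_\pm=\mathcal C+k(k\pm1)$ as quadratic forms. Apply Lemma~\ref{l:der} to the constant path $sh$, differentiate at $s=0$, and do the same for the rotated boosts. Using \eqref{e:omega} we obtain the equations of motion
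\[
L_\pm\varphi_k\Omega=-i\pi_{k\pm1}\Omega\,,\qquad\mathcal C\varphi_k\Omega=\wick{p'(\varphi)}_k\,\Omega\,,
\]
where $p(\lambda)=\sP_*(\lambda)+\frac12\lambda^2$. The Wick polynomial $\wick{p'(\varphi)}_k-\lambda_0\varphi_k$ has a non-zero component of degree $n-1$, and $\Omega>0$. Thus $\xi_k\doteq P\varphi_k\Omega\ne0$ for all $k$.

For $k\ge1$ let $\mu_k$ be the spectral measure of $\mathcal C$ in $\xi_k$. It is supported in $\lambda\ge-k(k-1)$. The identity $L_+\xi_k=L_-\xi_{k+2}$ gives
\[
\Bigl(1+\frac\lambda{(k+1)(k+2)}\Bigr)(k+2)\,{\rm d}\mu_{k+2}(\lambda)=\Bigl(1+\frac\lambda{k(k+1)}\Bigr)k\,{\rm d}\mu_k(\lambda)\,.
\]
We iterate this relation, starting from $k=1$ and from $k=2$. On the support of the initial measure all factors are positive, and their infinite products converge. Fatou's lemma gives $\inf_{k\ge1}k\|\xi_k\|^2>0$.

Let $e_k\in\h$ be the normalised Fourier modes. Since $\omega(k)\sim|k|$, the last bound and reflection symmetry show that
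\[
q(h)\doteq\|Pa^*(h)\Omega\|^2+\|Pa(h)\Omega\|^2
\]
satisfies $q(e_k)\ge c>0$ for all $k\ne0$. The form $q$ is bounded, and it is diagonal in the basis $(e_k)$ by rotation invariance. As $e^{-it\ell}h\to0$ weakly,
\[
\liminf_{t\to\infty}q(e^{-it\ell}h)\ge c\|h\|^2\,.
\]
On the other hand, $\Omega\in\sD(N^{1/2})$ implies that $(is)^{-1}(W(sh)-1)\Omega\to\Phi_F(h)\Omega$ as $s\to0$, uniformly for bounded $h$. So \eqref{e:wave} gives $e^{itL}\Phi_F(e^{-it\ell}h)\Omega\to\sW_+h\in\cH_1$. Applied to $h$ and $ih$, this shows that $q(e^{-it\ell}h)\to0$, a contradiction.
\end{proof}

\section{Summary}

Whatever the strength of the interaction, everything a geodesic observer can measure is a function of the free radiation which leaves through the future horizon. It is also a function of the free radiation which has entered through the past horizon. The two descriptions are related by a unitary operator which changes the number of particles and encodes the whole model. The heat bath helps in the proof: mixing makes all states look like the vacuum in the wedge at late times, so that estimates in the vacuum suffice.

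Two questions lie beyond our argument.
\begin{itemize}
\item[$i.)$] The proof of Theorem~\ref{t:all} is indirect. It gives no rate for the convergence of $\alpha^\circ_t\circ\alpha_{-t}$ to $\gamma_\pm^{-1}$.
\item[$ii.)$] We use that a change of mass is a unitarily implemented perturbation of the entire wedge. This rests on the compactness of the sphere, so the theorem makes no statement about the limit of infinite radius.
\end{itemize}

\end{document}
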